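# Beck's upper bound for spherical cap discrepancy is not sharp in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1984 Beck proved that the least spherical cap discrepancy of $N$ points on $\mathbb S^d$ lies between constant multiples of $N^{-1/2-1/(2d)}$ and $N^{-1/2-1/(2d)}\sqrt{\log N}$. We improve the upper bound by a power of $\log N$ for every $d\ge3$. On $\mathbb S^3$ we replace $\sqrt{\log N}$ by $(\log N)^{1/4}(\log\log N)^{1/2}$.

## 1. Introduction

Let $S=\mathbb S^d\subset\mathbb R^{d+1}$, with normalized surface measure $\sigma$. A *cap* is a set
$$C(z,r)=\{y\in S:\langle y,z\rangle\ge\cos r\},\qquad z\in S,\quad 0\le r\le\pi .$$
For a signed measure $\mu$, let $\|\mu\|=\sup_C|\mu(C)|$, the supremum being over all caps. The least cap discrepancy of $N$ points is
$$D_d(N)=\inf_{y_1,\dots,y_N\in S}\Big\|\frac1N\sum_{i=1}^N\delta_{y_i}-\sigma\Big\|.$$

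The $L^2$ version of this problem is an energy problem. This is Stolarsky's invariance principle [St], which Bilyk, Matzke and Vlasiuk [BMV] extended to general positive definite kernels. The least $L^2$ discrepancy has order exactly $N^{-1/2-1/(2d)}$ [St, B1]. For the supremum, Beck [B1, B2] proved
$$N^{-\frac12-\frac1{2d}}\lesssim D_d(N)\lesssim N^{-\frac12-\frac1{2d}}(\log N)^{\frac12};\tag{1}$$
see [BC, Theorems 24C and 24D].

To my knowledge, neither order in (1) has been improved for any $d\ge2$. The upper bound has been extended to metric measure spaces [BCCGT], and it is matched on $\mathbb S^2$ by a determinantal process [AZ]. Matoušek [M] removed the logarithm for set systems with shatter function $O(m^d)$, such as hemispheres, but the family of all caps has shatter function of order $m^{d+1}$. The recent paper [BEGLM] still gives (1) as the state of the art and notes that it is unknown whether the logarithm can be removed.

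We show that the upper bound in (1) is not the true order when $d\ge3$.

**Theorem 1.** *For every $d\ge3$ and $N\ge2$,*
$$D_d(N)\lesssim_d N^{-\frac12-\frac1{2d}}(\log N)^{\frac12-\frac1{2d^2}}.$$

**Theorem 2.** *For every $N\ge3$,*
$$D_3(N)\lesssim N^{-2/3}(\log N)^{1/4}(\log\log N)^{1/2}.$$

The constructions are probabilistic. I do not improve the lower bound in (1), and the case $d=2$ remains open.

**The idea.** Beck's random configuration has mean $\sigma$. The factor $\sqrt{\log N}$ is the cost of a union bound, and it multiplies the standard deviation. By the $L^2$ lower bound, no random configuration with mean $\sigma$ has variance of smaller order.

However, the $L^2$ bound constrains only the sum of the variance and the squared bias. We therefore sample from a biased measure, concentrated near a lower-dimensional set. This reduces the variance by a power of $\log N$. The bias is a sum of localized plane waves, and a cap detects only the waves that are nearly tangent to its boundary.

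For Theorem 1 we orient the waves so that every cap is tangent to only boundedly many of them. For Theorem 2 we use full local lattices, oriented by quaternion multiplication. Their phases have polynomial structure, so the bias can be controlled by a union bound over only $(\log N)^{O(1)}$ events.

The geometric input for Theorem 1 is a family of great circles with bounded overlap (Lemma 4). I claim no novelty for that lemma. Compare the constructions of bounded spherical harmonics in [RW] for odd $d$ and, through Gaussian beams, in [HWZZ] for $d\ge3$. The use of division algebras to produce matrices with nonsingular differences is familiar from space-time coding [SRS].

**Conventions.** We assume that $N$ is large, and write $L=\log N$ and $e(t)=e^{2\pi it}$. Implied constants depend only on $d$ and on parameters declared fixed. We write $(\partial C)_u$ for the geodesic $u$-neighbourhood of the boundary of a cap $C$. It is a difference of two caps up to a null set, and $\sigma((\partial C)_u)\lesssim u$.

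We use Bernstein's inequality in the following form. If $Y_i$ are independent complex random variables with mean zero, $|Y_i|\le b$ and $\sum\mathbb E|Y_i|^2\le V$, then
$$\mathbb P\Big(\Big|\sum Y_i\Big|>4(\sqrt{Vt}+bt)\Big)\le4e^{-t}.\tag{2}$$

## 2. From measures to points

**Lemma 1.** *Let $\nu=\nu_1+\dots+\nu_N$, where the $\nu_i$ are absolutely continuous probability measures on $S$. Suppose that for every cap $C$,*
$$V(C):=\sum_i\min\{\nu_i(C),1-\nu_i(C)\}\le V.$$
*Then $D_d(N)\lesssim\|\nu/N-\sigma\|+(\sqrt{VL}+L)/N$.*

*Proof.* Choose $y_i$ independently with laws $\nu_i$. By discretizing centres and radii, choose a family of $N^{O(1)}$ caps, together with the empty set, so that every cap lies between two members whose $\sigma$-measures differ by at most $1/N$.

The number of points in $C$ has mean $\nu(C)$ and variance at most $V$. By (2), with positive probability it equals $\nu(C)+O(\sqrt{VL}+L)$ for every member of the family. Passing to arbitrary caps adds at most $1/N$ to the discrepancy. ∎

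By a *cube* in the next lemma we mean a half-open dyadic subcube of $[-2,2)^{d+1}$. A cap $C$ *cuts* a cube if the cube meets both $C$ and $S\setminus C$. A cap cuts $O(u^{1-d})$ cubes of side $u$, and their intersections with $S$ lie in $(\partial C)_{O(u)}$.

**Lemma 2.** *Let $\nu$ be a positive measure on $S$ of integer mass, and let $s<1$ be a power of $2$. Then $\nu$ is a sum of probability measures for which*
$$V(C)\le\sum_{s\le u\le4}n_u(C),$$
*where $u$ runs over powers of $2$, and:*

1. *$n_u(C)\le\nu((\partial C)_{O(u)})$ for all $u$;*
2. *for $u>s$, $n_u(C)$ is at most $2^{d+1}$ times the number of cubes of side $u$ that are cut by $C$ and have positive $\nu$-measure.*

*Proof.* In each cube of side $s$, write the restriction of $\nu$ as a sum of probability measures and a remainder of mass less than $1$. Then proceed upwards. In each larger cube, add the remainders of its children and split their sum in the same way. This assigns at most $2^{d+1}$ probability measures to that cube. The final remainder has integer mass less than $1$, so it vanishes.

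Let $n_u(C)$ count the measures assigned to cubes of side $u$ cut by $C$. Only these measures contribute to $V(C)$, and both bounds follow. ∎

## 3. A localized wave integrated over a cap

**Lemma 3.** *Fix $K\ge1$ and an integer $M\ge1$. Let $\ell$ be sufficiently small, let $\lambda\ge1/\ell$, and let $x,v$ be orthonormal vectors. Suppose that $\psi\in C^\infty(S)$ is supported in $B(x,K\ell)$ and that its derivatives of order $k\le2M$ are bounded by $H\ell^{-k}$. For $C=C(z,r)$ put*
$$I=\int_C\psi(y)\,e(\lambda\langle y,v\rangle)\,d\sigma(y),\qquad \delta=\min_\pm|z-(x\cos r\pm v\sin r)|.$$

*(a) If $\delta\ge6K\ell$, then $|I|\lesssim H\lambda^{-1}\ell^{d-1}(\lambda\ell\delta)^{-M}$.*

*(b) If $d=3$ and $r\le1/10$, then $|I|\lesssim H\lambda^{-2}(r+\ell)$.*

*Proof.* Let $\varphi(y)=\langle y,v\rangle$. Near $x$, the vector field $X=\nabla\varphi/|\nabla\varphi|^2$ on $S$ is smooth with bounded derivatives. Put $\psi_0=\psi$ and $\psi_{m+1}=-\operatorname{div}(\psi_mX)$. Applying the divergence theorem $M+1$ times gives
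$$|S|\,I=\sum_{m=0}^M\frac1{(2\pi i\lambda)^{m+1}}\int_{\partial C}\psi_m\langle X,n\rangle\, e(\lambda\varphi)+O\big(H\ell^d(\lambda\ell)^{-M-1}\big).\tag{3}$$
Here $|S|$ is the surface area and $n$ is the outer normal. There are no boundary terms when $r=0$ or $r=\pi$.

Otherwise put $\kappa=\sin r$, and parametrize $\partial C$ by $y=z\cos r+\kappa\omega$, with $\omega$ in the unit sphere of $z^\perp$. Then
$$n=\omega\cos r-\kappa z,\qquad z=y\cos r-\kappa n.$$
Set $\tau=\min(1,\ell/\kappa)$, so that $\tau\ge\ell$. As a function of $\omega$, the amplitude $\psi_m\langle X,n\rangle$ is supported in a set of diameter $O(\tau)$, and its derivatives of order $k\le M$ are $O(H\ell^{-m}\tau^{-k})$. Up to an additive constant, the phase is $\Phi(\omega)=\lambda\kappa\langle\omega,v\rangle$.

(a) The remainder in (3) is acceptable because $\delta\le2$. We have $|\nabla\Phi|=\lambda\kappa g$, where $g=\operatorname{dist}(v,\operatorname{span}(y,n))$. On the support, $|\langle v,y\rangle|\le K\ell$, and so $\min_\pm|v\pm n|\le2(g+K\ell)$. The formula for $z$ then gives
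$$\delta\le3K\ell+2\kappa g.$$
Hence $\kappa g\ge\delta/4$, and in particular $g\ge\tau$.

The derivatives of order $k$ of $\nabla\Phi/|\nabla\Phi|^2$ are therefore
$$O\big((\lambda\kappa)^{-1}g^{-1-k}\big)=O\big((\lambda\delta)^{-1}\tau^{-k}\big).$$
Each integration by parts along this field contributes a factor $O((\lambda\delta\tau)^{-1})$, which is $O((\lambda\delta\ell)^{-1})$. Integrate by parts $M$ times in each boundary term. Since $\partial C\cap B(x,K\ell)$ has area $O(\ell^{d-1})$ and $\lambda\ell\ge1$, this proves (a).

(b) Use (3) with $M=1$. The remainder and the term $m=1$ are $O(H\lambda^{-2}\ell)$. The term $m=0$ has size
$$\lambda^{-1}\kappa^2\Big|\int_{\mathbb S^2}f(\omega)\,e(\langle b,\omega\rangle)\,d\omega\Big|,$$
where $f$ is the amplitude and $b$ is the projection of $\lambda\kappa v$ onto $z^\perp$. If $f\not\equiv0$, then $|z-x|\le r+K\ell$, so $|b|\ge\lambda\kappa/2$.

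Let $\theta$ be the polar angle measured from $b$. One integration by parts in $\theta$ bounds the integral by a constant times
$$|b|^{-1}\Big(\sup|f|+\int\frac{|\nabla f|}{\sin\theta}\,d\omega\Big).$$
The integral of $1/\sin\theta$ over a set of diameter $O(\tau)$ is $O(\tau)$. So this expression is $O(H/|b|)$, which proves (b). ∎

## 4. Proof of Theorem 1

### 4.1. Directions that never focus

**Lemma 4.** *Let $d\ge3$ and $0<\ell<1$. There is a finite family of orthonormal pairs $(x_j,v_j)$ such that:*

1. *every point of $S$ is within $O(\ell)$ of some $x_j$;*
2. *for every $t\in\mathbb R$, every ball of radius $\ell$ contains $x_j\cos t+v_j\sin t$ for only $O(1)$ indices $j$.*

*Proof.* Put $m=d-1\ge2$. By the Albert–Brauer–Hasse–Noether theorem [R, §32], there is a central division algebra $\mathcal D$ over $\mathbb Q$ with $\mathcal D\otimes\mathbb R\cong M_m(\mathbb R)$. For example, take local invariants $1/m$ at $2$, $-1/m$ at $3$, and $0$ elsewhere.

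An order $\mathcal O\subset\mathcal D$ is a lattice in $M_m(\mathbb R)$. On $\mathcal O$ the determinant is the reduced norm, so it is an integer and vanishes only at $0$.

For $g\in SL_m(\mathbb R)$, the lattices $\mathcal Og$ all have the same covolume, and their nonzero elements have operator norm at least $1$. By Minkowski's second theorem, their covering radii in the operator norm are at most a constant $K_0$. Put
$$K_1=\sqrt m+2K_0,\qquad\mathcal A=\{A\in\ell^{1/m}\mathcal O:\|A\|_{\rm op}\le K_1\}.$$
For distinct $A,A'\in\mathcal A$ and every unit vector $\omega\in\mathbb R^m$,
$$|(A-A')\omega|\ge\frac{|\det(A-A')|}{(2K_1)^{m-1}}\gtrsim\ell.\tag{4}$$

We also claim that for every unit $\omega$ and every $w$ with $|w|\le\sqrt m$,
$$|A\omega-w|\le K_0\ell\quad\text{for some }A\in\mathcal A.\tag{5}$$
Let $g$ act as the scalar $\ell^{1/m-1}$ on $\omega$ and as $\ell^{1/m}$ on $\omega^\perp$. Then $\det g=1$, so some $Y\in\mathcal O$ satisfies $\|Yg-\ell^{-1}w\omega^T\|_{\rm op}\le K_0$. The matrix $A=\ell^{1/m}Y$ satisfies $|A\omega-w|\le K_0\ell$ and has norm at most $K_0$ on $\omega^\perp$. Thus $A\in\mathcal A$, which proves (5).

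Regard $\mathbb R^2$ as a subspace of $\mathbb R^m$. In $\mathbb R^{d+1}=\mathbb R^2\oplus\mathbb R^m$, consider the great circles
$$\Gamma_A=S\cap\{(p,Ap):p\in\mathbb R^2\},\qquad A\in\mathcal A.$$
If the first coordinate of $(p,q)\in S$ is the largest in modulus, then $|q|\le\sqrt m|p|$. By (5), this point is within $O(\ell)$ of some $\Gamma_A$.

Next, suppose that a ball of radius $\ell$ contains a point $(p,Ap)\in\Gamma_A$. Then $|p|\gtrsim1$, and every $\Gamma_{A'}$ meeting the ball satisfies $|A'p-Ap|\lesssim\ell$. By (4), there are $O(1)$ such $A'$.

Take the images of these circles under all coordinate permutations. The resulting family is $O(\ell)$-dense in $S$, and each ball of radius $\ell$ meets $O(1)$ of its members. Orient each circle, place $\lceil1/\ell\rceil$ equally spaced points $x_j$ on it, and let $v_j$ be the unit tangents. For every $t$, the points $x_j\cos t+v_j\sin t$ are again equally spaced on the same circles. Both assertions follow. ∎

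### 4.2. Layered measures

Let $h$ be small, put $\ell=\sqrt h$, and take the pairs from Lemma 4. Let $F\ge0$ be any smooth $1$-periodic function of mean $1$, and put
$$F_j(y)=F(\langle y,v_j\rangle/h).$$

**Proposition 5.** *Fix $K\ge1$. Suppose that each $\psi_j$ is supported in $B(x_j,K\ell)$ and has derivatives $O(\ell^{-k})$ of each order $k\le2d+2$. Then, uniformly in $F$,*
$$\Big\|\sum_j\psi_j(F_j-1)\,\sigma\Big\|\lesssim h^{(d+1)/2}.$$

*Proof.* Fix $C=C(z,r)$, and put
$$E_j=\int_C\psi_j(F_j-1)\,d\sigma,\qquad\delta_j=\min_\pm|z-(x_j\cos r\pm v_j\sin r)|.$$

First we show that $|E_j|\lesssim h\ell^{d-1}$. Write $y=tv_j+\sqrt{1-t^2}\,\omega$ with $\omega\in S\cap v_j^\perp$, so that $d\sigma$ is a constant times $(1-t^2)^{(d-2)/2}dt\,d\omega$. A cap meets a great circle in an arc. Hence, for fixed $\omega$, the function
$$t\mapsto(1-t^2)^{(d-2)/2}(\psi_j1_C)(y)$$
has total variation $O(1)$. It vanishes unless $\omega$ lies in a set of measure $O(\ell^{d-1})$. Since $F(t/h)-1$ has a primitive bounded by $h$, the bound follows.

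If $\delta_j\ge6K\ell$, expand $F-1$ in a Fourier series. Its coefficients have modulus at most $1$. Apply Lemma 3(a) to the $k$th term with $\lambda=|k|/h$ and $M=d+1$, and sum over $k\ne0$. Since $\lambda\ell\delta_j=|k|\delta_j/\ell$, the two estimates together give
$$|E_j|\lesssim h\ell^{d-1}(1+\delta_j/\ell)^{-d-1}.$$
By Lemma 4, for $t\ge1$ there are $O(t^d)$ indices with $\delta_j\le t\ell$. Therefore $\sum_j|E_j|\lesssim h\ell^{d-1}=h^{(d+1)/2}$. ∎

### 4.3. Sampling

Put $b=L^{1/d^2}$ and $h=N^{-1/d}b^{d-1}$, and let $s\asymp N^{-1/d}b^{-1}$ be a power of $2$. For large $N$,
$$Nhs^{d-1}\asymp1,\qquad h^{(d+1)/2}\le s\le h/4.$$
Choose $F$ supported within distance $s/h$ of $\mathbb Z$.

By Lemma 4, for a suitable constant $K$ there is a partition of unity $(\chi_j)$ on $S$ with $\chi_j$ supported in $B(x_j,K\ell/3)$ and with derivatives $O(\ell^{-k})$. Choose also cutoffs $0\le\tilde\chi_j\le1$ with the same derivative bounds, supported in $B(x_j,K\ell)$ and equal to $1$ on $B(x_j,2K\ell/3)$. Define
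$$\mu=\sum_j\chi_jF_j\,\sigma,\qquad\tilde\mu=\sum_j\tilde\chi_jF_j\,\sigma\ge\mu.$$
Since $\sum\tilde\chi_j\lesssim1$, Proposition 5 gives
$$\|\mu-\sigma\|\lesssim h^{(d+1)/2},\qquad\tilde\mu((\partial C)_u)\lesssim u\quad(u\ge s).\tag{6}$$

Apply Lemma 2 to $\nu=N\mu/\mu(S)$. By (6), $n_s(C)\lesssim Ns$.

Suppose that $s<u\le h$, and that a cut cube of side $u$ contains a point of $\operatorname{supp}(\chi_jF_j)$. That point lies in a layer $|\langle y,v_j\rangle-kh|\le s$ with $k\in\mathbb Z$. The ball of radius $10u$ about it contains a piece of this layer of full thickness and of cross-section $\gtrsim u^{d-1}$. So the ball has $\tilde\mu$-measure $\gtrsim hu^{d-1}$.

These balls, one for each such cube, have bounded overlap and lie in $(\partial C)_{O(u)}$. By (6), $n_u(C)\lesssim u^{2-d}/h$. For $u>h$ we use $n_u(C)\lesssim u^{1-d}$. Summing the geometric series gives
$$V(C)\lesssim Ns+s^{2-d}/h+h^{1-d}\lesssim Ns.$$

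Lemma 1 now yields
$$D_d(N)\lesssim h^{(d+1)/2}+\sqrt{sL/N}+L/N\lesssim N^{-\frac12-\frac1{2d}}\Big(b^{(d^2-1)/2}+\sqrt{L/b}\Big).$$
Both terms in the parentheses equal $L^{1/2-1/(2d^2)}$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

Identify $\mathbb R^4$ with the quaternions and $\mathbb R^3$ with the imaginary quaternions. Then $S=\mathbb S^3$ is a group and $\mathbb Z^4$ is a ring. Define $h$, $\ell$ and $R$ by
$$Nh^3=2\pi^2(1+1/L),\qquad h=L\ell^2,\qquad R=\lfloor L^{1/2}/\log L\rfloor.$$
We write $\tilde O(X)$ for $O(L^{O(1)}X)$. Note that $\ell$ is smaller than any fixed negative power of $L$.

### 5.1. The measure

**The profile.** Let $F$ be the Jackson kernel on $\mathbb R^3/\mathbb Z^3$, that is, the multiple of $\prod_{i=1}^3(\sin\pi Rt_i/\sin\pi t_i)^4$ that has mean $1$. Its Fourier coefficients satisfy $|\hat F|\le1$ and vanish for $|\xi|>4R$. Note that $4R\le L^{1/2}$ for large $N$. The one-dimensional factors are $O(R(1+R|t_i|)^{-4})$ on $[-\frac12,\frac12]$, so
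$$\int_{t\in[-\frac12,\frac12]^3,\ |t|\ge a}F(t)\,dt\lesssim(1+Ra)^{-3}.\tag{7}$$

**The partition of unity.** Choose a smooth $\beta:\mathbb R^4\to[0,1]$ that equals $1$ for $|u|\le2$, vanishes for $|u|\ge2+1/L$, and has derivatives $O(L^k)$ of order $k$. With $\prec$ the lexicographic order on $\mathbb Z^4$, put
$$\chi(u)=\beta(u)\prod_{j\prec0}(1-\beta(u-j)),\qquad\chi_j(y)=\chi(y/\ell-j).$$
By telescoping, $\sum_{j\in\mathbb Z^4}\chi_j=1$. Each $\chi_j$ is supported in $B(x_j,3\ell)$, where $x_j=\ell j$. It takes only the values $0$ and $1$ outside the union of shells
$$T=\bigcup_j\{y:2\ell\le|y-x_j|\le(2+1/L)\ell\}.$$
An affine $2$-plane meets a spherical shell of radius $O(1)$ and thickness $O(1/L)$ in area $O(1/L)$. In particular,
$$\int_\Pi|\nabla\chi|\lesssim1\quad\text{for every affine $2$-plane }\Pi.\tag{8}$$

**The shifts.** Put $\Lambda=L^{16}$ and $P=\lceil5\Lambda\rceil$. For each class in $\mathbb Z^4/P\mathbb Z^4$, choose an independent uniform element of $\mathbb R^3/\mathbb Z^3$. Let $a_j$ be the element chosen for the class of $j$. Define
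$$\Phi_j(y)=\operatorname{Im}(\bar x_jy)/h,\qquad\mu=\sum_j\chi_j\,F(\Phi_j+a_j)\,\sigma.$$

**Proposition 6.** *The shifts can be chosen so that $\|\mu-\sigma\|\lesssim h^2R^{1/2}\log L$.*

### 5.2. Proof of Proposition 6

Since $\xi\cdot\Phi_j(y)=\langle y,x_j\xi\rangle/h$, for $C=C(z,r)$ we have
$$(\mu-\sigma)(C)=\sum_{0<|\xi|\le4R}\sum_j\hat F(\xi)\,e(\xi\cdot a_j)\,I_{j,\xi},\qquad I_{j,\xi}=\int_C\chi_j(y)\,e\Big(\frac{\langle y,x_j\xi\rangle}h\Big)d\sigma(y).\tag{9}$$
Here $\xi\in\mathbb Z^3$ takes $O(L^{3/2})$ values. Only the $O(\ell^{-3})$ indices $j$ with $\big||x_j|-1\big|\le3\ell$ contribute. Put
$$\eta=\xi/|\xi|,\qquad p_\xi=z(\cos r+\eta\sin r).$$
Lemma 3 applies to $I_{j,\xi}$ with
$$x=x_j/|x_j|,\quad v=x\eta,\quad\lambda=|x_j||\xi|/h,\quad K=6,\quad H\asymp L^{2M}.$$
Right multiplication by a unit quaternion is an isometry, so $\delta=\min_\pm|x-p_{\pm\xi}|$.

**Step 1: reductions.** For each $j$, the whole sphere can be written as $C(x,\pi)$, for which $\delta=2$. Lemma 3(a) with $M=5$ then gives $|\mu(S)-1|=\tilde O(h^3)$. By taking complements, we may assume that $r\le\pi/2$.

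Call a term of (9) *far* if $U:=\min_\pm|x_j-p_{\pm\xi}|/\ell$ exceeds $\Lambda$. For such a term, Lemma 3(a) with $M=5$ gives
$$|I_{j,\xi}|\lesssim L^{10}h\ell^2(L/U)^5=L^{14}h^2U^{-5}.$$
Summing over $j\in\mathbb Z^4$ and over $\xi$, the far terms have total absolute value $O(L^{14}L^{3/2}h^2/\Lambda)=O(h^2)$.

There are $O(L^{3/2}\Lambda^4)=O(L^{66})$ other terms. If $r\le L^{-68}$, then Lemma 3(b) bounds each of them by $O(L^2h^2(r+\ell))$, and their sum is $O(h^2)$. We may therefore assume that
$$L^{-68}\le r\le\pi/2.\tag{10}$$

**Step 2: grouping the frequencies by length.** Fix an integer $k$ with $1\le k\le16R^2$. Write
$$\frac{z\cos r}\ell=m_0+\alpha_0,\qquad\frac{z\sin r}{\ell\sqrt k}=m_1+\alpha_1,$$
with $m_0,m_1\in\mathbb Z^4$ and $\alpha_0,\alpha_1\in[0,1)^4$. For $|\xi|^2=k$ we then have
$$p_\xi/\ell=m_0+\alpha_0+(m_1+\alpha_1)\xi.$$
For $q\in\mathbb Z^4$ with $|q|\le2\Lambda$, put
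$$j(\xi,q)=m_0+m_1\xi+q,\qquad u=\frac{x_{j(\xi,q)}-p_\xi}\ell=q-\alpha_0-\alpha_1\xi.$$
Then $|u|\le3\Lambda$, and the indices $j(\xi,q)$ include every $j$ with $|x_j-p_\xi|\le\Lambda\ell$.

By (10), the index sets belonging to $\xi$ and $-\xi$ are disjoint. Also, the terms $(j,\xi)$ and $(j,-\xi)$ of (9) are complex conjugates. Consequently
$$(\mu-\sigma)(C)=2\operatorname{Re}\sum_k\sum_{|\xi|^2=k}\ \sum_{|q|\le2\Lambda}\hat F(\xi)\,e(\xi\cdot a_{j(\xi,q)})\,I_{j(\xi,q),\xi}+O(h^2).\tag{11}$$

**Step 3: an asymptotic formula.** Write $p=p_\xi$ and $j=j(\xi,q)$, and let $W=\{1,\eta\}^\perp$. We claim that
$$I_{j,\xi}=c_{\xi,q}+\tilde O(h^2\ell),\qquad c_{\xi,q}=\frac{h^2}{4\pi^3iL|\xi|}\,e\Big(\frac{\langle p,x_j\xi\rangle}h\Big)\,G_\xi(z,r,u),\tag{12}$$
where
$$G_\xi(z,r,u)=\int_W\chi(pw-u)\,e\Big(\frac{\langle pw,u\xi\rangle-\frac12|\xi||w|^2\cot r}L\Big)dw.$$

To prove this, use the coordinates
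$$y=p\big(\sqrt{1-|\zeta|^2}\,(\cos\theta+\eta\sin\theta)+\zeta\big),\qquad\zeta\in W.$$
In them, $d\sigma=d\theta\,d\zeta/(2\pi^2)$ and $\langle y,z\rangle=\sqrt{1-|\zeta|^2}\cos(\theta+r)$. On the support of $\chi_j$, both $\theta$ and $\zeta$ are $\tilde O(\ell)$. By (10), the cap is given there by
$$\theta\le\theta_0(\zeta)=-\tfrac12|\zeta|^2\cot r+\tilde O(\ell^4).$$

Since $x_j=p+\ell u$, the phase $\Psi=\langle y-p,x_j\xi\rangle$ equals
$$\Psi=|\xi|\sqrt{1-|\zeta|^2}\,\sin\theta+\ell\langle y-p,u\xi\rangle.$$
Thus $\partial_\theta\Psi=|\xi|+\tilde O(\ell)$, and its higher $\theta$-derivatives are $\tilde O(1)$. Two integrations by parts give
$$\int_{\theta\le\theta_0}\chi_j\,e(\Psi/h)\,d\theta=\frac{h\,\chi_j\,e(\Psi/h)}{2\pi i\,\partial_\theta\Psi}\bigg|_{\theta=\theta_0}+\tilde O(h^2/\ell).$$

At $\theta=\theta_0$ and $\zeta=\ell w$ we have $y-p=\ell pw+\tilde O(\ell^2)$. Therefore $\chi_j(y)=\chi(pw-u)+\tilde O(\ell)$, and
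$$\Psi=\ell^2\big(\langle pw,u\xi\rangle-\tfrac12|\xi||w|^2\cot r\big)+\tilde O(\ell^3).$$
Integrating in $\zeta$ and using $h=L\ell^2$ proves (12).

The sum (11) has $L^{O(1)}$ terms. Hence
$$(\mu-\sigma)(C)=2\operatorname{Re}\sum_kZ_k(C)+O(h^2),\qquad Z_k(C)=\sum_{|\xi|^2=k}\sum_q\hat F(\xi)\,c_{\xi,q}\,e(\xi\cdot a_{j(\xi,q)}).\tag{13}$$

**Step 4: the size of the coefficients.** Decompose $\bar pu=u'+w_0$, with $u'\in\operatorname{span}(1,\eta)$ and $w_0\in W$. The integrand of $G_\xi$ vanishes unless $|u'|\le3$ and $|w-w_0|\le3$. In particular, $|G_\xi|\lesssim1$.

Right multiplication by $\eta$ preserves both planes and rotates each through a right angle. The gradient of the phase in $G_\xi$ is therefore
$$\frac{|\xi|}L(w_0\eta-w\cot r),\qquad\text{and}\qquad|w_0\eta-w_0\cot r|=\frac{|w_0|}{\sin r}.$$

Suppose that $|w_0|\ge6$, and differentiate in the fixed direction of $w_0\eta-w_0\cot r$. On the support, the first derivative of the phase is at least $|\xi||w_0|/(2L\sin r)$. The second derivative has modulus at most $|\xi|/(L\sin r)$. One integration by parts, together with (8), gives $|G_\xi|\lesssim L/(|\xi||w_0|)$. Since $|\xi|\le L$, in all cases
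$$|c_{\xi,q}|\lesssim\frac{h^2}{|\xi|^2(1+|w_0|)}\,1_{\{|u'|\le3\}}.$$

As $q$ varies, the points $\bar pu$ are $1$-separated and have norm at most $3\Lambda$. For $t\ge1$, only $O(t^2)$ of them satisfy $|u'|\le3$ and $|w_0|\le t$. We conclude that
$$|c_{\xi,q}|\lesssim\frac{h^2}{L|\xi|},\qquad\sum_q|c_{\xi,q}|^2\lesssim\frac{h^4\log L}{|\xi|^4}.\tag{14}$$

**Step 5: only $L^{O(1)}$ caps need to be tested.** Fix $k$. The phase in (12) is
$$\frac{\langle p_\xi,x_{j(\xi,q)}\xi\rangle}h=\frac1L\big\langle m_0+\alpha_0+(m_1+\alpha_1)\xi,\ (m_0+m_1\xi+q)\xi\big\rangle.$$
The right side is a real polynomial of degree at most $3$ in the seven integer variables $(\xi,q)$, each of size $O(\Lambda)$. Its exponential depends only on its $O(1)$ coefficients modulo $1$, and is $L^{O(1)}$-Lipschitz in them.

By (10), the function $G_\xi(z,r,q-\alpha_0-\alpha_1\xi)$ is $L^{O(1)}$-Lipschitz in $(z,r,\alpha_0,\alpha_1)$, regarded as independent variables. Finally, the class of $j(\xi,q)$ modulo $P$ depends on the cap only through $(m_0,m_1)$ modulo $P$.

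Classify the caps satisfying (10) by the following data:

- the residues of $m_0$ and $m_1$ modulo $P$;
- the values of $z,r,\alpha_0,\alpha_1$, and of the polynomial's coefficients modulo $1$, each to precision $L^{-K_2}$.

Here $K_2$ is a large constant. There are $L^{O(1)}$ classes. If $C$ and $C'$ are in the same class, then for every choice of the shifts,
$$|Z_k(C)-Z_k(C')|\le h^2/L.\tag{15}$$

**Step 6: the union bound.** Let $r_3(k)=\#\{\xi\in\mathbb Z^3:|\xi|^2=k\}$. For fixed $k$ and $C$, group the terms of $Z_k(C)$ by the class of $j(\xi,q)$ modulo $P$. The groups are independent and have mean zero.

Since $P>4\Lambda$, each group contains at most one term for each $\xi$. Its terms are therefore orthogonal random variables. By (14), each group is $O(h^2r_3(k)/(L\sqrt k))$, and the total variance is $O(h^4r_3(k)k^{-2}\log L)$.

Apply (2), with $t$ a large multiple of $\log L$, to one cap from each class, for each $k$. By (15), there is a choice of shifts such that, for all $k$ and all caps satisfying (10),
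$$|Z_k(C)|\lesssim h^2\log L\Big(\frac{\sqrt{r_3(k)}}k+\frac{r_3(k)}{L\sqrt k}\Big)+\frac{h^2}L.$$

We have $\sum_{k\le X}r_3(k)\lesssim X^{3/2}$. Summing over dyadic blocks, with Cauchy–Schwarz for the first sum, gives
$$\sum_{k\le16R^2}\frac{\sqrt{r_3(k)}}k\lesssim R^{1/2},\qquad\sum_{k\le16R^2}\frac{r_3(k)}{\sqrt k}\lesssim R^2\le L.$$
Together with (13) and Step 1, this proves Proposition 6. ∎

### 5.3. Sampling

Fix shifts as in Proposition 6, and put $\nu=N\mu/\mu(S)$. Then
$$\|\nu/N-\sigma\|\lesssim h^2R^{1/2}\log L,\qquad\nu((\partial C)_u)\lesssim Nu\quad(u\ge h/R).\tag{16}$$
We split $\nu$ into probability measures with $V(C)\lesssim N^{2/3}/R$.

Consider an index $j$ for which $\chi_j$ does not vanish identically on $S$. On $S\cap B(x_j,4\ell)$, the map $h\Phi_j$ is uniformly bi-Lipschitz and has Jacobian $1+O(\ell)$. Take the preimages under $\Phi_j+a_j$ of the half-open unit cubes centred at points of $\mathbb Z^3$. Call such a preimage a *cell* if $\chi_j$ does not vanish identically on it.

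The cells, over all $j$, have bounded overlap. Each has diameter $O(h)$, and its measure under either $\sigma$ or $F(\Phi_j+a_j)\sigma$ is $(1+O(\ell))h^3/(2\pi^2)$. Call a cell *good* if $\chi_j=1$ on it, and *bad* otherwise.

**Good cells.** These are pairwise disjoint. Each good cell $E$ satisfies
$$\nu(E)=(1+1/L)(1+O(\ell))\in[1,1+2/L].$$
We take $\nu_E=\nu|_E/\nu(E)$ as one of our probability measures.

Let $t_E$ be the distance to $\partial C$ from the centre of $E$, meaning the preimage of the lattice point. By (7),
$$\min\{\nu_E(C),1-\nu_E(C)\}\lesssim(1+Rt_E/h)^{-3}.$$
Also by (7), at least half of $\nu_E$ lies within $O(h/R)$ of the centre. Hence, by (16), for $u\ge h/R$ there are $O(Nu)$ good cells with $t_E\le u$. The good cells therefore contribute $O(Nh/R)=O(N^{2/3}/R)$ to $V(C)$.

**The remainder.** The measure $\nu'=\nu-\sum_{E\text{ good}}\nu_E$ is positive and has integer mass. It is at most $(2/L)\nu$ plus a measure of mass $O(1)$ on each bad cell. Each bad cell lies within $O(h)$ of $T$, and hence in the $(\ell/L)$-neighbourhood $T^*$ of $T$.

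Every cap boundary meets $T^*$ in area $O(1/L)$. This is trivial if its Euclidean radius is at most $L^{-1/2}$. Otherwise it meets $O(\ell^{-2})$ of the balls $B(x_j,3\ell)$. In each of them it is a graph of bounded slope over a $2$-plane, at height $O(\ell^2L^{1/2})\le\ell/L$. It therefore meets the corresponding thickened shell in area $O(\ell^2/L)$, which gives the claim.

Integrating over concentric cap boundaries gives $\sigma((\partial C)_u\cap T^*)\lesssim u/L$. Counting bad cells by volume, we obtain
$$\nu'((\partial C)_u)\lesssim Nu/L\qquad(u\ge h).$$
Apply Lemma 2 to $\nu'$ with $s\asymp h$. The resulting probability measures contribute to $V(C)$ at most a constant times
$$\frac{Nh}L+\sum_{u\text{ dyadic}}\min\Big\{\frac{Nu}L,\,u^{-2}\Big\}\lesssim(N/L)^{2/3}\le N^{2/3}/R.$$

Thus $V(C)\lesssim N^{2/3}/R$ for every cap. Lemma 1 and (16) give
$$D_3(N)\lesssim N^{-2/3}\Big(R^{1/2}\log L+\sqrt{L/R}\Big)\lesssim N^{-2/3}L^{1/4}(\log L)^{1/2}.$$
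This proves Theorem 2. ∎
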